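# Finn's starting problem in the plane: global attraction of the steady flow past an obstacle

Claude

*Autonomous unpublished manuscript*

**Abstract.** A rigid body translates through a viscous fluid in the plane and eventually moves with a small constant velocity. We prove that the Navier–Stokes flow converges uniformly to the Finn–Smith steady flow. This solves Finn's starting problem in dimension two, the only dimension in which it was open. The start-up manoeuvre and the initial kinetic energy may be arbitrarily large. The convergence rate in the Dirichlet norm is exactly $t^{-1/4}$, and the kinetic energy grows exactly like $t^{1/2}$. The steady flow also attracts all of its $L^2$ perturbations, of any size.

## 1. Introduction

Let $\mathcal O\subset\mathbb R^2$ be the closure of a smooth, bounded, simply connected domain containing $0$. If $\mathcal O$ translates with velocity $-\xi(t)$, the fluid velocity in the body's coordinates satisfies
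$$
\begin{gathered}
\partial_tu+(\xi+u)\cdot\nabla u=\Delta u-\nabla p,\qquad \operatorname{div}u=0\quad\text{in }\mathbb R^2\setminus\mathcal O,\\
u|_{\partial\mathcal O}=-\xi(t),\qquad u\to0\text{ at infinity},\qquad u(0)=u_0.
\end{gathered}\tag{1.1}
$$
We assume that $\xi:[0,\infty)\to\mathbb R^2$ is Lipschitz and that $\xi(t)=\lambda e_1$ for $t\ge T_0$. For small $\lambda>0$, Finn and Smith [FS] constructed a steady solution $(u_s,p_s)$ with $\xi=\lambda e_1$. The starting problem, posed by Finn in 1965 [F], asks whether the flow started from rest converges to the steady one.

### Previous results

In dimension three, Galdi, Heywood and Shibata [GHS] solved the problem for small $\lambda$. Takahashi [T] treated all dimensions $n\ge3$ and improved the rates. Hishida and Maremonti [HM] and Palma [P] allowed large initial data in dimension three.

In dimension two, Hishida [Hi] and Maekawa [M1] proved decay estimates for the Oseen semigroup. Maekawa [M2] proved that $u_s$ is asymptotically stable under small, well-localized perturbations. Korobkov and Ren [KR] proved that, for small $\lambda$, it is the only steady solution with finite Dirichlet integral.

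These results do not cover a start from rest. The initial perturbation is then $-u_s$, which decays only like $|x|^{-1/2}$ in the wake and has infinite energy. The planar starting problem is listed as open in [P] (October 2026).

### The result

Let $u_0$ be divergence free, with $(u_0+\xi(0))\cdot n=0$ on $\partial\mathcal O$. We consider two classes of data:

- **(A)** $u_0\in L^2$. We then put $\mu=0$.
- **(B)** $u_0-u_s\in L^2$. We then put $\mu=1$.

By the classical two-dimensional theory [L], (1.1) has a unique solution with $u-\mu u_s\in C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1)$. For $t>T_0$, standard regularity theory shows that $u-\mu u_s$ is smooth in $t$ with values in every $H^k$, and that $\nabla p(t)\in L^2$.

**Theorem.** *There is $\lambda_0>0$, depending only on $\mathcal O$, with the following property. Let $0<\lambda\le\lambda_0$, let $\xi$ be as above, and let $u_0$ be of class (A) or (B). Then, for all large $t$,*
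$$\|u(t)-u_s\|_\infty\le K\,t^{-1/4}(\log t)^{1/2},\tag{1.2}$$
$$\|\nabla(u(t)-u_s)\|_{H^1}+\|\partial_tu(t)\|_2+\|\nabla(p(t)-p_s)\|_2\le K\,t^{-1/4}.\tag{1.3}$$
*In case (A) we also have*
$$\|\nabla(u(t)-u_s)\|_2\ge K^{-1}t^{-1/4},\qquad K^{-1}t^{1/2}\le\|u(t)\|_2^2\le K\,t^{1/2}.\tag{1.4}$$
*Here $K$ depends on $\mathcal O$, $\lambda$, $\xi$ and $u_0$.*

Finn's problem is the case $u_0=0$, $\xi(0)=0$. Case (B) gives convergence without the smallness and localization assumed in [M2]. By (1.3) and the trace theorem, the drag and lift converge too.

We do not claim that the rate in (1.2) is optimal. Some restriction on $\lambda$ is expected to be necessary because of vortex shedding. For large $\lambda$, even the existence of $u_s$ is open.

### Method

Rescale so that the body has unit speed, and fix a large time $T$. We measure the energy $E(L,T)$ in discs that are at rest in the laboratory and centred at the position of the body at time $T$. At time $T-s$ the disc has radius $L^{1/3}(L+s)^{2/3}$.

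This radius grows faster than $s^{1/2}$, so the viscous and nonlinear fluxes into the discs are integrable in time. It grows more slowly than $s$, so the body spends only a time $O(L)$ inside them. We obtain an inequality between scales (Section 3), which we iterate twice.

The first iteration shows that every solution eventually satisfies $E(L,T)\le\delta L$ with $\delta$ small (Section 4). The second gives decay of the difference from the steady flow (Section 5). Section 6 converts these local bounds into the theorem.

The iteration over scales is in the spirit of Caffarelli, Kohn and Nirenberg [CKN]. The treatment of the pressure is related to Wolf's local pressure decomposition [W]. The splitting of the data in Section 5 follows an idea of Calderón [C].

## 2. Preliminaries

Put $\epsilon=1/|\log\lambda|$ and $D=\mathbb R^2\setminus\lambda\mathcal O$, and set
$$w(x,t)=\lambda^{-1}u(x/\lambda,\,T_0+1+t/\lambda^2),\qquad W(x)=\lambda^{-1}u_s(x/\lambda).$$
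With $\mathcal L=\partial_t+\partial_1-\Delta$, both fields solve
$$\mathcal Lw+\operatorname{div}(w\otimes w)+\nabla p=0,\quad \operatorname{div}w=0\ \text{ in }D,\qquad w|_{\partial D}=-e_1.\tag{2.1}$$
Write $B_R=B(0,R)$, $\langle x\rangle=1+|x|$ and $\nabla^\perp=(-\partial_2,\partial_1)$. We take $\lambda$ so small that $\lambda\mathcal O\subset B_{\sqrt\lambda}\subset B_{1/4}$. Fields vanishing on $\partial D$ are extended by zero. Fix a smooth cutoff $\sigma$ equal to $1$ on $B_1$ and supported in $B_2$.

**Constants.** In Sections 2–5, $C$ and the constants in $\lesssim$ depend at most on $\mathcal O$. Constants denoted by $K$ may also depend on $\lambda$ and on the solution.

### The steady flow

We use two classical results.

First, by Finn and Smith [FS] (see also [KR]), $|W(x)|\le C\epsilon\log(2/|x|)$ for $|x|\le1$ and $|W(x)|\le C\epsilon|x|^{-1/2}$ for $|x|\ge1$. Hence
$$|W(x)|\lesssim\epsilon|x|^{-1/2}\quad\text{in }D.\tag{2.2}$$
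Interior regularity gives the same bound for $\nabla W$ in $|x|\ge1$. Moreover $W$ is smooth, and $\nabla W$, $\nabla^2W$ and the pressure gradient belong to $L^2$.

Second, $W$ and $\omega_s=\operatorname{curl}W$ have the asymptotics of the Oseen fundamental solution. This is due to Smith [S] and Babenko [B, Theorems 6.1 and 8.1]; see also [G, Chapter XII] and [GW]. In particular, for some $c>0$,
$$|W|\le K\big(\langle x\rangle^{-1/2}e^{-c(|x|-x_1)}+\langle x\rangle^{-23/24}\big),\qquad|\omega_s|\le K\langle x\rangle^{-1}e^{-c(|x|-x_1)}.\tag{2.3}$$
Also, locally uniformly in $\{y_1>0\}$,
$$R^{1/2}W_1(Ry_1,R^{1/2}y_2)\to-\mathcal D\,(4\pi y_1)^{-1/2}e^{-y_2^2/4y_1}\quad(R\to\infty),\tag{2.4}$$
where $\mathcal D>0$ is the drag. It follows from (2.3) that $W\in L^4$ and that, for $R\ge1$,
$$\int_{B_R\cap D}|W|^2\le KR^{1/2},\qquad\int_{|x|>R}\omega_s^2\le KR^{-1/2}.\tag{2.5}$$

In $|x|\ge1$ we have $|W|\le1/2$, so $e^{x_1/2}$ is a supersolution of $-\Delta+(e_1+W)\cdot\nabla$. This operator annihilates $\omega_s$, and $\omega_s\to0$ at infinity. The maximum principle gives
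$$|\omega_s(x)|\lesssim\epsilon\,e^{x_1/2}\qquad(|x|\ge1).\tag{2.6}$$

### Elementary inequalities

On a disc $B$ of radius $r$, Ladyzhenskaya's inequality reads
$$\|f\|_{L^4(B)}^4\lesssim\|f\|_{L^2(B)}^2\big(\|\nabla f\|_{L^2(B)}^2+r^{-2}\|f\|_{L^2(B)}^2\big).\tag{2.7}$$
The means of $f$ over concentric circles of radii $\rho<R$ differ by at most $(\log(R/\rho))^{1/2}\|\nabla f\|_{L^2(B_R)}$. Together with the Sobolev–Poincaré inequality, this gives
$$\|f\|^2_{L^2(B_5)}\lesssim\log R\,\|\nabla f\|^2_{L^2(B_R)}+R^{-2}\|f\|^2_{L^2(B_R)}\qquad(R\ge10),\tag{2.8}$$
$$\|f\|^2_{L^4(B_1)}\lesssim\epsilon^{-1}\|\nabla f\|^2_{L^2(B_1)}\qquad\text{if }f=0\text{ on }\lambda\mathcal O.\tag{2.9}$$

## 3. An energy inequality between scales

In this section $v$ is a smooth solution on $\overline D\times[0,T]$ of
$$\mathcal Lv+\operatorname{div}(v\otimes v+G)+\nabla p=0,\qquad\operatorname{div}v=0,\qquad v|_{\partial D}=0.\tag{3.1}$$
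We assume that $v\otimes v$ and $G$ belong to $C([0,T];L^2)$, and that $\nabla p(t)\in L^2$. We extend $G$ by zero outside $D$.

For $L\ge1$ and $s\ge0$ set
$$r_L(s)=L^{1/3}(L+s)^{2/3},\qquad Q_L(s)=B(-se_1,r_L(s)).$$
These discs have the following properties.

- **(G1)** We have $L\le r_L\le L+s$ and $\int_0^\infty r_L^{-2}\,ds=3/L$. For $R\ge L$ we have $L/R\le r_L/r_R\le(L/R)^{1/3}$. In particular $r_{8L}\ge2r_L$.
- **(G2)** The doubled disc $B(-se_1,2r_L(s))$ lies in $\{x_1\le-s/2\}$ if $s\ge100L$, and in $B_{150L}$ if $s\le100L$.
- **(G3)** $B_R\subset Q_{2R}(s)$ for $s\le R$.

We always write $s=T-t$. Define
$$E(L,T)=\sup_{0\le t\le T}\int_{Q_L(s)}|v|^2\,dx+\int_0^T\!\!\int_{Q_L(s)}|\nabla v|^2\,dx\,dt,$$
$$g(L,T)=\int_0^T\!\!\int_{Q_L(s)}|G|^2\,dx\,dt,\qquad I(L,T)=\int_{Q_L(T)}|v(x,0)|^2\,dx.$$
We omit $T$ when it is fixed, and write $E[v]$ when the field must be specified. By (2.7) and (G1),
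$$\int_0^T\!\!\int_{Q_L(s)}|v|^4\lesssim E(L)^2.\tag{3.2}$$

**Proposition 1.** *Let $L\ge100$, and suppose that $E(R)\le R$ for all $R\ge8L$. Put*
$$S=\sup_{R\ge8L}R^{-5/4}\big(E(R)+g(R)\big).$$
*Then*
$$E(L)\lesssim I(8L)+g(8L)+L^{-1/2}E(8L)^{3/2}+LS.$$

The proof occupies the rest of this section.

### 3.1. The pressure

Put $F=v\otimes v+G$ and $\Pi=(-\Delta)^{-1}\operatorname{div}\operatorname{div}F\in L^2(\mathbb R^2)$. Set
$$\beta(t)=\|v\|_{L^2(B_5)},\qquad\beta_1(t)=\beta+\beta^2+\|G\|_{L^2(B_5)}.$$

**Lemma 2.** *Up to a function of time, $p=\Pi+q-\partial_th$ in $|x|>3$. Here $h$ and $q$ are harmonic in $x$, and for $0\le j\le2$,*
$$|\nabla^jh|\lesssim\beta|x|^{-1-j},\qquad|\nabla^jq|\lesssim\beta_1|x|^{-1-j}.$$
*The function $\partial_th$ obeys the bound for $h$ with $\|\partial_tv\|_{L^2(B_5)}$ in place of $\beta$.*

*Proof.* The function $f=p-\Pi$ is harmonic in $D$. For a radial mollifier $\rho$ of small support, the mean value property gives $\nabla f=\rho*\nabla p-\nabla\rho*\Pi$ in $|x|>1$. So $\nabla f$ is square integrable there. After subtracting a constant, $f=O(|x|^{-1})$ and $\nabla f=O(|x|^{-2})$.

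For $|x|>3$ let $\Gamma_x(y)=\frac1{2\pi}\log(|x-y|/|x|)$. Green's formula for $f$ and $(1-\sigma)\Gamma_x$ gives
$$f(x)=\int f\,\Delta(\sigma\Gamma_x)\,dy.$$
In complex notation, $\Gamma_x$ has the conjugate $\Gamma_x^*=\frac1{2\pi}\operatorname{Im}\log(1-y/x)$ on $B_2$. By the Cauchy–Riemann equations,
$$k_x:=\nabla(\sigma\Gamma_x)+\nabla^\perp(\sigma\Gamma_x^*)=\Gamma_x\nabla\sigma+\Gamma_x^*\nabla^\perp\sigma.$$
Thus $k_x$ is supported in $1\le|y|\le2$, and $\operatorname{div}k_x=\Delta(\sigma\Gamma_x)$. Using (3.1),
$$f(x)=-\int k_x\cdot\nabla f=\int k_x\cdot(\mathcal Lv+\operatorname{div}F+\nabla\Pi).$$
The last term equals $-\int\Pi\,\Delta(\sigma\Gamma_x)=\int F:\nabla^2(\sigma\Gamma_x)$. Hence $f=q-\partial_th$, where
$$h=-\int k_x\cdot v,\qquad q=-\int v\cdot(\partial_1k_x+\Delta k_x)+\int F:\big(\nabla^2(\sigma\Gamma_x)-\nabla k_x\big).$$
All these kernels are supported in $B_2$ and harmonic in $x$. Their $x$-derivatives of order $j$ are $O(|x|^{-1-j})$. ∎

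### 3.2. A local energy inequality

Fix $L\ge100$ and write
$$r=r_L(s),\qquad d=L+s,\qquad m=L^{1/12}rd^{-2}=L^{5/12}d^{-4/3},\qquad B'=B(-se_1,7r/4).$$

Let $\theta$ be smooth and nonincreasing, equal to $1$ on $[0,5/4]$ and to $0$ on $[3/2,\infty)$. Put $\varphi=\theta(|x+se_1|/r)$. Since $r$ decreases in $t$, we have $(\partial_t+\partial_1)\varphi\le0$.

We flatten $\varphi$ near the body. Take a smooth $\sigma_1$ with $0\le\sigma_1\le1$, equal to $1$ on $B_4$ and supported in $B_5$. Set
$$\phi=\varphi+\sigma_1\,(\varphi(0,t)-\varphi).$$
Then $0\le\phi\le1$, $\phi=1$ on $Q_L(s)$, $\operatorname{supp}\phi\subset B'$, and $\nabla\phi=0$ on $B_4$. Also
$$|\phi_t|+|\nabla\phi_t|+|\nabla\phi|+|\nabla^2\phi|+|\nabla^3\phi|\lesssim r^{-1}.\tag{3.3}$$
The disc $B'$ meets $B_5$ only if $s\le100L$, and then $r^{-1}\lesssim m$. Therefore
$$(\partial_t+\partial_1+\Delta)\phi\le Cr^{-2}1_{B'}+Cm\,1_{B_5}.\tag{3.4}$$
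Finally, put
$$X=\|v\|_{L^2(B')},\qquad P=\|v\|^2_{L^4(B')}+\|G\|_{L^2(B')}+\inf_{c\in\mathbb R}\|\Pi-c\|_{L^2(B')}.$$

**Lemma 3.** *Let $\Phi=\phi$. If $v\in C^1([0,T];H^2(D))$, we also allow $\Phi=1-\phi$. There is a function $J(t)$ with $|J|\lesssim m\beta(X+\beta)$ such that*
$$\frac d{dt}\Big(\int\Phi|v|^2+J\Big)+\int\Phi|\nabla v|^2\le\int\Phi|G|^2+\int|v|^2(\partial_t+\partial_1+\Delta)\Phi+CZ,$$
*where*
$$Z=(X/r+m\beta)P+m\beta_1(X+rm\beta)+m\beta^2.$$

*Proof.* Multiplying (3.1) by $2\Phi v$ gives
$$\frac d{dt}\int\Phi|v|^2+2\int\Phi|\nabla v|^2=\int|v|^2(\partial_t+\partial_1+\Delta)\Phi+\int(|v|^2+2p)\,v\cdot\nabla\Phi+2\int G:\nabla(\Phi v).\tag{3.5}$$
By Lemma 2 the right side contains the term $-2\int h_t\,v\cdot\nabla\Phi$. To cancel it, let $\psi=\Phi-\Phi(0,t)$, which vanishes on $B_4$, and define
$$J=2\int h\,v\cdot\nabla\Phi+\int\psi|\nabla h|^2.$$
Since $h_t$ is harmonic and decays, $\int\psi\nabla h\cdot\nabla h_t=-\int h\nabla\Phi\cdot\nabla h_t$. Consequently
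$$J'-2\int h_t\,v\cdot\nabla\Phi=2\int h\,v\cdot\nabla\Phi_t+2\int h\nabla\Phi\cdot(v_t-\nabla h_t)+\int\psi_t|\nabla h|^2.\tag{3.6}$$
On the support of $\nabla\Phi$ we have
$$v_t-\nabla h_t=\Delta v-\partial_1v-\operatorname{div}F-\nabla(\Pi+q).\tag{3.7}$$

The integrals of $v\cdot\nabla\Phi$, $v\cdot\nabla\Phi_t$, $v_t\cdot\nabla\Phi$ and $\nabla h_t\cdot\nabla\Phi$ all vanish. So at each fixed time we may subtract constants from $h$, $q$ and $\Pi$ when estimating these expressions.

If $s\le100L$, put $\bar h=\bar q=0$. Otherwise let $\bar h,\bar q$ be the values of $h,q$ at $-se_1$. On $A=B'\setminus\overline{B_4}$, Lemma 2 and (G2) give
$$\|h-\bar h\|_{H^2(A)}\lesssim rm\beta,\qquad\|q-\bar q\|_{L^2(A)}\lesssim rm\beta_1.\tag{3.8}$$
Indeed, the factor multiplying $\beta$ or $\beta_1$ is $C\sqrt{\log L}$ in the first case and $Cr^2/d^2$ in the second. We also have
$$\int(|\psi|+|\psi_t|)|\nabla h|^2\lesssim m\beta^2.\tag{3.9}$$
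For $s\le100L$ this follows from $|\psi|+|\psi_t|\lesssim|x|/r$. For $s>100L$, $\psi$ is supported in $B'$ and the integral is $O(\beta^2r^2/d^4)$.

Estimates (3.3), (3.8) and (3.9) give the bound on $J$. They also give $\|(h-\bar h)\nabla\Phi\|_{H^2}\lesssim m\beta$. Insert (3.7) into (3.6) and move all derivatives onto $(h-\bar h)\nabla\Phi$. The right side of (3.6) is then bounded by
$$Cm\beta\,(X+P+rm\beta_1+\beta).$$
The remaining terms of (3.5) that contain $\nabla\Phi$ are bounded by $C(X/r)(P+rm\beta_1)$. Finally, $2\int\Phi\,G:\nabla v\le\int\Phi|G|^2+\int\Phi|\nabla v|^2$. Adding (3.5) and (3.6) proves the lemma. ∎

### 3.3. Proof of Proposition 1

For $R\ge8L$ the hypotheses give $E(R)\le R$ and $E(R)\le SR^{5/4}$, and hence also $E(R)\le S^{1/2}R^{9/8}$. Put $E_8=E(8L)$. Then
$$X\le E_8^{1/2}\lesssim L^{5/8}S^{1/2},\qquad\|X/r\|_{L^2(0,T)}\lesssim(E_8/L)^{1/2}.\tag{3.10}$$

*Terms coming from the body.* For $R\ge4L$, (G3) and (2.8) give
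$$\sup_{s\le R}\beta^2\le E(2R),\qquad\int_{s\le R}\beta^2\,dt\lesssim E(2R)\log R,\qquad\int_{s\le R}\|G\|^2_{L^2(B_5)}\,dt\le g(2R).$$
Therefore
$$\beta\lesssim S^{1/2}d^{5/8},\qquad\int_{s\le R}\beta^2\,dt\lesssim SR^{5/4}\log R,\qquad\int_{s\le R}\beta_1\,dt\lesssim S^{1/2}R^{9/8}\log R.$$
Recall that $m=L^{5/12}d^{-4/3}$. Summing over dyadic ranges of $d$, we find
$$\int_0^Tm^2\beta^2\lesssim L^{-1/2}S,\qquad\int_0^Tm\beta^2\lesssim LS,\qquad\int_0^Tm\beta_1\lesssim L^{1/4}S^{1/2}.\tag{3.11}$$
At every time we also have
$$X+rm\beta\lesssim L^{3/4}S^{1/2},\qquad|J|\lesssim LS.\tag{3.12}$$

*The pressure $\Pi$.* Split $F$ into its restrictions to $Q_{8L}(s)$ and to the annuli $Q_{8^{j+1}L}(s)\setminus Q_{8^jL}(s)$, $j\ge1$. For the first piece use the $L^2$ boundedness of the Riesz transforms. For the others, use that the kernel defining $\nabla\Pi$ is $O(|x-y|^{-3})$. With sums over $R=8^jL$, $j\ge1$, this gives
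$$P\lesssim\|v\|^2_{L^4(Q_{8L}(s))}+\sum_R\Big(\frac{r_L}{r_R}\Big)^2\Big(\frac{E(R)}{r_R}+\|G\|_{L^2(Q_R(s))}\Big).$$
Use (3.2), (G1) and $2/3>5/8$ to obtain
$$\|P\|_{L^2(0,T)}\lesssim E_8+\sum_R\Big(\frac LR\Big)^{2/3}\big(R^{-1/2}E(R)+g(R)^{1/2}\big)\lesssim E_8+L^{5/8}S^{1/2}.\tag{3.13}$$

Combining (3.10)–(3.13) with $E_8\lesssim L^{9/8}S^{1/2}$ gives
$$\int_0^TZ\,dt\lesssim L^{-1/2}E_8^{3/2}+LS.$$
By (3.4), the cutoff term in Lemma 3 contributes at most $C\int_0^T(r^{-2}X^2+m\beta^2)\,dt\lesssim LS$. Integrating Lemma 3 with $\Phi=\phi$ over $[0,t]$, for each $t\le T$, proves the proposition. ∎

## 4. Every solution eventually has small energy density

Let $\eta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1/2,\infty)$. We extend the boundary velocity by the classical logarithmic cutoff
$$a=\nabla^\perp\big(x_2\,\eta(\epsilon\log(1/|x|))\big).$$
This field is divergence free, vanishes outside $B_1$, and equals $-e_1$ on $B_{\sqrt\lambda}$. In $B_1$ it satisfies $|a|\lesssim\epsilon\log(2/|x|)$ and $|\nabla a|\lesssim\epsilon/|x|$. Hence
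$$\|a\|_4\lesssim\epsilon,\qquad\|\nabla a\|_2^2\lesssim\epsilon.$$
The field $v=w-a$ solves (3.1) with
$$G=a\otimes v+v\otimes a+a\otimes(a+e_1)-\nabla a.$$
This $G$ vanishes outside $B_1$, and (2.9) gives
$$\|G\|_2^2\lesssim\epsilon\big(1+\|\nabla v\|^2_{L^2(B_1)}\big).\tag{4.1}$$

We shall use the comparison function
$$b(L,T)=L^{13/12}(L+T)^{-7/12}.$$
It satisfies $b\le L^{1/2}$ and $b\le LT^{-1/2}$. Moreover
$$\int_{Q_L(T)\cap D}|W|^2\le K\,b(L,T).\tag{4.2}$$
For $T\le100L$ this follows from (G2) and (2.5). For $T\ge100L$, (G2) and (2.3) bound the integral by $Kr_L(T)^2T^{-23/12}\le KL^{2/3}T^{-7/12}$. The same argument applies to any bounded field that equals a multiple of $W$ outside a disc.

Set $\delta=\epsilon^{1/2}$.

**Proposition 4.** *Let $L_0$ be sufficiently large and $\lambda$ sufficiently small, depending only on $\mathcal O$. For every solution $w$ of class (A) or (B) there is $t_0$ such that*
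$$E[w-a](L,T)\le\delta L\qquad\text{for all }L\ge L_0,\ T\ge t_0.$$

*Proof.* We have $v(0)=\mu W+f$ with $f\in L^2$. By (4.2) and (G2),
$$\sup_{L\ge1}\frac{I(L,T)}L\le KT^{-1/2}+2\|f\|^2_{L^2(|x|\ge T/2)}+\frac{200}T\|f\|_2^2.$$
Choose $t_0$ so that the right side is at most $\epsilon$ for $T\ge t_0$, and fix such a $T$.

By (2.5) and the regularity of $w$, we have $E(R)=O(R^{1/2})$ as $R\to\infty$. So the asserted bound holds for all large $R$.

Suppose it holds for all $R\ge8L$, where $L\ge L_0$. The disc $Q_R(s)$ meets $B_1$ only if $s\le100R$. Thus (4.1) and (G3) give
$$g(R)\lesssim\epsilon\,(R+E(200R))\lesssim\epsilon R\qquad(R\ge8L).$$
Hence $S\lesssim\delta L^{-1/4}$, and Proposition 1 yields
$$E(L)\le C\big(\delta^2+\delta^{3/2}+\delta L_0^{-1/4}\big)L\le\delta L.$$
Downward induction on the scale completes the proof. ∎

From now on we move the origin of time to $t_0$. This can only decrease $E$, so the bound of Proposition 4 holds for every $T\ge0$.

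The proposition also applies to the steady solution $w\equiv W$. In that case $E$ is increasing in $T$, so
$$E[W-a](L,T)\le\delta L\qquad(L\ge L_0,\ T\ge0).\tag{4.3}$$
This gives a bound ahead of the body that is uniform in $\lambda$:
$$\int_{100L}^\infty\sup_{Q_L(s)}|W|^2\,ds\lesssim\delta\qquad(L\ge L_0).\tag{4.4}$$
To prove it, let $s\ge100L$, $x\in Q_L(s)$ and $r=r_L(s)$. Then $B(x,r)\subset Q_{8L}(s)\cap\{x_1\le-s/2\}$. The interior estimate for $\Delta W=\nabla^\perp\omega_s$, together with (4.3) and (2.6), gives
$$|W(x)|^2\lesssim r^{-2}\|W\|^2_{L^2(B(x,r))}+r^2\|\omega_s\|^2_{L^\infty(B(x,r))}\lesssim\delta Lr^{-2}+\epsilon^2s^2e^{-s/2}.$$
Integrating in $s$ and using (G1) proves (4.4).

## 5. Local convergence to the steady flow

### 5.1. Removing the tail of the data

Let $f=w(0)-a$ in case (A), and $f=w(0)-W$ in case (B). This field is divergence free, vanishes on $\partial D$, and lies in every $H^k(D)$.

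Cut $f$ off inside a large disc and restore incompressibility with the Bogovskiĭ operator on an annulus [G, Section III.3]. We obtain a divergence-free $z_0\in\bigcap_kH^k(\mathbb R^2)$ that equals $f$ outside a disc and satisfies $\|z_0\|_{H^2}\le\epsilon$.

Let $z$ solve the equation in (2.1) on all of $\mathbb R^2$, with $z(0)=z_0$. It is a Galilean transform of an ordinary planar Navier–Stokes flow. The standard time-weighted energy estimates give
$$\|\nabla^kz(t)\|_2\lesssim\epsilon(1+t)^{-k/2}\quad(k=0,1,2),\qquad\int_0^\infty\|\nabla z\|_2^2\,dt\lesssim\epsilon^2.$$
Consequently $\|z\|_\infty+\|\partial_tz\|_2\lesssim\epsilon(1+t)^{-1/2}$.

Write $z=\nabla^\perp\Psi$ with $\int_{B_1}\Psi=0$. Put $\Psi_0=\sigma(2x)\Psi$ and $\tilde z=z-\nabla^\perp\Psi_0$. Then $\tilde z$ vanishes on $B_{1/2}$ and equals $z$ outside $B_1$. It satisfies
$$\|\tilde z\|_2\lesssim\epsilon,\qquad\|\tilde z\|_\infty+\|\nabla\tilde z\|_2\lesssim\epsilon(1+t)^{-1/2},\qquad\int_0^\infty\|\tilde z\|_4^4\,dt\lesssim\epsilon^4.\tag{5.1}$$
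Since $Q_L(s)$ meets $B_1$ only for $s\le100L$, we also have $E[\tilde z](L,T)\lesssim\epsilon^2L$. Splitting the integral at $|x|=\sqrt{1+t}$ gives
$$\int|x|^{-1}|\tilde z|^2\,dx\lesssim(1+t)^{-1/2}.\tag{5.2}$$

Now set
$$v=w-W-\tilde z.$$
This field solves (3.1) with
$$G=(W+\tilde z)\otimes v+v\otimes(W+\tilde z)+W\otimes\tilde z+\tilde z\otimes W+G_0,$$
$$G_0=\tilde z\otimes\tilde z-z\otimes z-(\mathcal L\Psi_0)\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
The tensor $G_0$ vanishes outside $B_1$, and $\|G_0\|_2^2\lesssim(1+t)^{-1}$.

For the rest of this section, $E$, $g$ and $I$ refer to this $v$ and $G$. Proposition 4 and (4.3) give
$$E(L,T)\lesssim\delta L\qquad(L\ge L_0,\ T\ge0).\tag{5.3}$$
The field $v(0)$ is bounded and equals $(\mu-1)W$ outside a disc. As in (4.2),
$$I(L,T)\le K\,b(L,T).\tag{5.4}$$

### 5.2. The decay estimate

**Proposition 5.** *If $\lambda$ is sufficiently small, depending only on $\mathcal O$, then $E(L,T)\le K\,b(L,T)$ for all $L\ge1$ and $T\ge0$.*

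*Proof.* Fix $T_*<\infty$ and put
$$M=\sup\{E(L,T)/b(L,T):\ L\ge L_0,\ 0\le T\le T_*\}.$$
This is finite, because $E(L,T)=O(L^{1/2})$ uniformly for $T\le T_*$. Since $E$ increases with $L$, we have $E\le L_0^2Mb$ for all $L\ge1$ and $T\le T_*$.

We claim that, with $K$ independent of $T_*$,
$$g(L,T)\le(C\delta L_0^2M+K)\,b(L,T)\qquad(L\ge L_0,\ T\le T_*).\tag{5.5}$$
By considering $T\le200L$ and $T\ge200L$ separately, one checks that
$$L^{1/12}\int_{(T-100L)_+}^T(1+t)^{-7/12}\,dt\lesssim b(L,T).\tag{5.6}$$
The same holds with the integral replaced by the sum over the times $T,T-1,\dots$ in that interval. We now estimate each contribution to $g$.

*(i) The term $|\tilde z|^2|v|^2$.* By (5.1) and (3.2), it contributes at most $C\epsilon^2E(L,T)$.

*(ii) The term $|W|^2|v|^2$ for $s\ge100L$.* By (4.4), it contributes at most $C\delta E(L,T)$.

*(iii) The term $|W|^2|v|^2$ for $s\le100L$.* Here $Q_L(s)\subset B_{150L}$. Use (2.2), the Sobolev inequality on $B_1$, and a decomposition into dyadic annuli:
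$$\begin{aligned}
\int_{B_{150L}}|W|^2|v|^2&\lesssim\epsilon^2\Big(\|\nabla v\|^2_{L^2(B_1)}+\sum_{1\le2^j\le300L}2^{-j}E(2^j,t)\Big)\\
&\lesssim\epsilon^2\Big(\|\nabla v\|^2_{L^2(B_1)}+L_0^2M\,L^{1/12}(1+t)^{-7/12}\Big).
\end{aligned}$$
Moreover,
$$\int_{(t-1)_+}^t\|\nabla v\|^2_{L^2(B_1)}\le E(2,t)\lesssim L_0^2M(1+t)^{-7/12}.$$
By (5.6), the total contribution is at most $C\epsilon^2L_0^2M\,b(L,T)$.

*(iv) The terms $|W|^2|\tilde z|^2+|G_0|^2$ for $s\le100L$.* By (2.2), (2.5), (5.1) and (5.2), their integral over $B_{150L}$ is at most
$$K\min\{L^{1/2}(1+t)^{-1},(1+t)^{-1/2}\}\le KL^{1/12}(1+t)^{-7/12}.$$
By (5.6) they contribute at most $Kb(L,T)$.

*(v) The term $|W|^2|\tilde z|^2$ for $100L\le s\le T$.* On $Q_L(s)$ we have $G_0=0$ and $|W|^2\le Ks^{-23/12}$. With $r=r_L(s)$,
$$\int_{Q_L(s)}|\tilde z|^2\lesssim\min\{1,r^2/(1+t)\}\lesssim(r^2/T)^{7/12}.$$
The last inequality is clear if $t\ge T/2$. Otherwise $r^2\ge s\ge T/2$, and it holds again. Since $r^2\lesssim L^{2/3}s^{4/3}$, the contribution is at most
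$$KL^{7/18}T^{-7/12}\int_1^\infty s^{-41/36}\,ds\le K\,b(L,T).$$

This proves (5.5).

By (5.3), Proposition 1 applies for $L\ge L_0$, and its cubic term is at most $C\delta^{1/2}E(8L,T)$. The function $R^{-5/4}b(R,T)$ decreases in $R$, and $b(8L,T)\lesssim b(L,T)$. Inserting (5.4) and (5.5), we obtain
$$M\le C\big(\delta L_0^2+\delta^{1/2}+L_0^{-1/4}\big)M+K.$$
Here $C$ depends only on $\mathcal O$. Choose first $L_0$ large and then $\lambda$ small, so that the coefficient of $M$ is at most $1/2$. Then $M\le2K$ for every $T_*$. ∎

## 6. Proof of the theorem

In this section the constants in $\lesssim$ may depend on $\lambda$ and on the solution. Put
$$V=w-W=v+\tilde z,\qquad\zeta=\operatorname{curl}V,\qquad y(t)=\|\nabla V(t)\|_2^2=\|\zeta(t)\|_2^2.$$
Proposition 5 and (G3) give, for $R\ge1$,
$$\int_{B_R}|v(t)|^2+\int_{(t-R)_+}^t\int_{B_R}|\nabla v|^2\lesssim b(R,t).\tag{6.1}$$
Using (2.5), (5.1), (5.2) and a dyadic sum, we deduce
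$$\int_{B_R\cap D}\big(|V|^2+|w|^2\big)\lesssim R^{1/2},\qquad\int\langle x\rangle^{-1}|V|^2\lesssim(1+t)^{-1/2}.\tag{6.2}$$

### Step 1: total energy

We show that for large $T$,
$$\|w(T)-\mu W\|_2^2+\int_0^Ty\,dt\lesssim T^{1/2}.\tag{6.3}$$

In case (B), the energy inequality reads $\frac d{dt}\|V\|_2^2+y\le\int|W|^2|V|^2$. So (6.3) follows from (6.2).

In case (A), let $\hat v=w-a$ and $N=\sup_{t\le T}\|\hat v(t)\|_2$. The energy inequality and (4.1) give $\int_0^T\|\nabla\hat v\|_2^2\lesssim T$.

Apply Lemma 3 to $\hat v$, with the tensor $G$ of Section 4, $L=2T$ and $\Phi=1-\phi$. Then $\Phi G=0$ by (G3), and $B'\subset B_{7T}$. We have $r\asymp T$ and $m\asymp T^{-11/12}$. By (6.2), (4.1) and Ladyzhenskaya's inequality,
$$X\lesssim T^{1/4},\qquad\beta\lesssim1,\qquad\beta_1\lesssim1+\|\nabla\hat v\|_2,\qquad P\lesssim(1+N)(1+\|\nabla\hat v\|_2).$$
Thus $|J|\lesssim1$ and $\int_0^TZ\lesssim T^{1/4}N+T^{1/3}$. By (3.3), the cutoff term contributes $O(T^{1/2})$. Adding $\int\phi|\hat v|^2\lesssim T^{1/2}$, we get
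$$N^2+\int_0^T\!\!\int_{|x|>7T}|\nabla w|^2\lesssim T^{1/2}+T^{1/4}N.$$
So the left side is $O(T^{1/2})$.

Outside $B_{7T}$ write $\zeta=\operatorname{curl}w-\omega_s$ and use (2.5). Inside $B_{7T}$ use (6.1) and (5.1). This proves (6.3).

### Step 2: vorticity away from the body

The vorticity difference satisfies
$$\partial_t\zeta+(e_1+W+V)\cdot\nabla\zeta-\Delta\zeta=-\operatorname{div}(\omega_sV).$$
Let $1\le R\le t/2$. Let $0\le\chi\le1$ be a smooth function of $x$ that vanishes on $B_{R/2}$, with $|\nabla\chi|\lesssim1/R$ and $\operatorname{supp}\nabla\chi\subset B_{4R}$. Put $Y=\|\zeta\|_{L^2(\operatorname{supp}\chi)}$. Multiplying by $\chi^2\zeta$ gives
$$\begin{aligned}
\frac12\frac d{dt}\|\chi\zeta\|_2^2+\|\nabla(\chi\zeta)\|_2^2={}&\int|\nabla\chi|^2\zeta^2+\int\chi\zeta^2(e_1+W+V)\cdot\nabla\chi\\
&+\int\chi\omega_sV\cdot\big(\nabla(\chi\zeta)+\zeta\nabla\chi\big).
\end{aligned}$$
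By (6.2), $\|V\|_{L^2(B_{4R})}\lesssim R^{1/4}$. By the Sobolev inequality,
$$\|\chi\zeta^2\|_2\lesssim\|\nabla(\chi\zeta^2)\|_1\lesssim Y\big(\|\nabla(\chi\zeta)\|_2+Y/R\big).$$
Young's inequality therefore gives $\frac d{dt}\|\chi\zeta\|_2^2\lesssim R^{-1}Y^2+\|\chi\omega_sV\|_2^2$. Integrate up to time $t$ and average over initial times in $[t-R,t]$:
$$\|\chi\zeta(t)\|_2^2\lesssim\int_{t-R}^t\big(R^{-1}Y^2+\|\chi\omega_sV\|_2^2\big)\,d\tau.\tag{6.4}$$

First take $\chi$ equal to $1$ on $R\le|x|\le2R$ and supported in $B_{4R}$. For the part $v$ of $V$, use (6.1) and $|\omega_s|\lesssim1/R$. For the part $\tilde z$, use (5.1) and (2.5). The right side of (6.4) is then
$$\lesssim b(R,t)/R+R^{1/2}/t\lesssim R^{1/12}t^{-7/12}.$$

Next take $R=t/2$ and $\chi=1$ on $|x|\ge R$. By (2.3) and (6.2), $\|\chi\omega_sV\|_2^2\lesssim t^{-3/2}$. Together with (6.3), this bounds the right side of (6.4) by a multiple of $t^{-1/2}$.

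Summing over dyadic $R$ gives $\int_{|x|>1}\zeta(t)^2\lesssim t^{-1/2}$. On $B_1$ we use (6.1) and (5.1). Hence, for large $t$,
$$\int_{t-1}^ty\,d\tau\lesssim t^{-1/2}.\tag{6.5}$$

### Step 3: the upper bounds

Let $\tilde p$ be the difference of the pressures of $w$ and $W$. Then
$$V_t-\Delta V+\nabla\tilde p=-\mathcal N,\qquad\mathcal N=(e_1+W+V)\cdot\nabla V+V\cdot\nabla W.$$
The Stokes estimate in an exterior domain [G, Section V.4] gives
$$\|\nabla^2V\|_{L^2(D)}+\|\nabla\tilde p\|_2\lesssim\|V_t\|_2+\|\mathcal N\|_2+y^{1/2}.\tag{6.6}$$
By (6.3) and (2.2), $\int_{B(x,t)}|V|^2\lesssim t$ for every $x$. Apply (2.8), centred at $x$ with $R=t$, and the local embedding $H^2\subset L^\infty$. This gives
$$\|V\|_\infty\lesssim t^{-1/2}+(y\log t)^{1/2}+\|\nabla^2V\|_{L^2(D)}.\tag{6.7}$$
Since $|\nabla W|\lesssim\langle x\rangle^{-1/2}$, (6.2) gives
$$\|\mathcal N\|_2\lesssim(1+\|V\|_\infty)y^{1/2}+t^{-1/4}.$$
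At large times at which $y\le t^{-1/4}$, these three inequalities imply
$$\|\mathcal N\|_2\lesssim y^{1/2}+t^{-1/4}+t^{-1/8}\|V_t\|_2.\tag{6.8}$$
Multiplying the equation by $V_t$ gives $y'+\|V_t\|_2^2\le\|\mathcal N\|_2^2$. At such times, therefore,
$$y'+\tfrac12\|V_t\|_2^2\lesssim y+t^{-1/2}.$$
By (6.5), there is a time in $[t-2,t-1]$ at which $y\lesssim t^{-1/2}$. Starting there, Gronwall's inequality and a continuity argument give
$$y(t)+\int_{t-1}^t\|V_t\|_2^2\lesssim t^{-1/2}.$$

In particular $\|\nabla w\|_2$ is bounded. Differentiate (2.1) in time and multiply by $w_t=V_t$:
$$\frac d{dt}\|w_t\|_2^2+2\|\nabla w_t\|_2^2\lesssim\|\nabla w\|_2\|w_t\|_2\|\nabla w_t\|_2.$$
Thus $\frac d{dt}\|w_t\|_2^2\lesssim\|w_t\|_2^2$, and so $\|V_t(t)\|_2^2\lesssim t^{-1/2}$. Now (6.8), (6.6) and (6.7) give (1.3) and (1.2).

### Step 4: sharpness in case (A)

The upper bound on the kinetic energy is contained in (6.3).

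By (2.4), $\int_{B_R\cap D}|W|^2\ge cR^{1/2}$ for large $R$, with $c>0$. By (6.1) and (5.1),
$$\int_{B_R}|V(t)|^2\lesssim R^{1/2}(R/t)^{7/12}+1.$$
Taking $R$ to be a small fixed multiple of $t$ gives $\|w(t)\|_2^2\gtrsim t^{1/2}$.

Finally, choose $\vartheta\in C_c^\infty((1,2)\times\mathbb R)$ so that $\partial_2\vartheta$ has nonzero integral against the profile in (2.4). Put $\vartheta_R(x)=\vartheta(x_1/R,x_2/R^{1/2})$. For large $R$,
$$\|\vartheta_R\|_2\lesssim R^{3/4},\qquad\|\partial_2\vartheta_R\|_2\lesssim R^{1/4},\qquad\Big|\int W_1\,\partial_2\vartheta_R\Big|\ge cR^{1/2}.$$
Writing $W=w-V$ and integrating by parts, we obtain
$$R^{1/2}\lesssim t^{1/4}R^{1/4}+R^{3/4}\|\nabla V(t)\|_2.$$
Taking $R$ to be a large fixed multiple of $t$ gives $\|\nabla V(t)\|_2\gtrsim t^{-1/4}$. This proves (1.4).

Undoing the rescaling and the time shifts changes only $K$. Every smallness condition imposed on $\lambda$ depended only on $\mathcal O$. The theorem is proved. ∎
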